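# PBW degenerations of flag varieties in all Lie types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the simple Lie algebras for which PBW-graded modules embed into tensor products as Cartan components: they are exactly the classical ones and $G_2$. In types $B$ and $D$ we deduce that Feigin's degenerate flag varieties are flat degenerations, that they are Gorenstein Fano varieties with rational singularities, and that they satisfy the Borel–Weil theorem. In types $F_4,E_6,E_7,E_8$ we give explicit counterexamples, which also disprove Vinberg's generation conjecture there for every homogeneous order.

## 1. Introduction

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ be a complex simple Lie algebra, with Bourbaki numbering. The irreducible module $V_\lambda$ has the PBW filtration $F_s=\mathrm U(\mathfrak n^-)_{\le s}v_\lambda$. The associated graded space $V^a_\lambda$ is a module over $\mathrm{Sym}(\mathfrak n^-)$. Feigin's degenerate flag variety [Fe] is
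$$\mathcal F^a_\lambda=\overline{\{[e^Xv_\lambda]:X\in\mathfrak n^-\}}\subset\mathbb P(V_\lambda^a).$$
Say that $\mathfrak g$ has the **Cartan property** if the natural map
$$V^a_{\lambda+\mu}\to V^a_\lambda\otimes V^a_\mu,\qquad v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu,\tag{1}$$
is injective for all dominant $\lambda,\mu$. The geometric theory of the varieties $\mathcal F^a_\lambda$ rests on this property.

### Previous results

- The Cartan property holds in types $A$ and $C$, by Feigin, Fourier and Littelmann [FFoL1, FFoL2]. Flatness, normality, rationality of singularities and the Borel–Weil theorem were proved in these types in [Fe, FF, FFiL]. Cerulli Irelli and Lanini [CL] showed that the varieties are Schubert varieties for larger groups.
- The property holds for $G_2$ and $D_4$ by Gornitskii [G1, G2] (see also [FFoL3]), and for $B_3$ by Backhaus and Kus [BK]. The latter also treat certain multiples of fundamental weights in type $B_n$.
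- For general orthogonal algebras and general weights, the results of Makhlin [M1], Gornitskii [G3] and Enugandla–Fang–Fourier–Steinert [EFFS] concern other filtrations.
- Makhlin [M2] showed that the analogous property can fail for Demazure modules in type $A$.

To my knowledge, the question was open for $B_n$ with $n\ge4$, for $D_n$ with $n\ge5$, and for $F_4,E_6,E_7,E_8$. We settle all these cases.

### New results

**Theorem A.** *A simple Lie algebra has the Cartan property if and only if it is of type $A_n$, $B_n$, $C_n$, $D_n$ or $G_2$. The map (1) is not injective for $(\lambda,\mu)=(\omega_1,\omega_3)$ in type $F_4$, or for $(\omega_2,\omega_3)$ in types $E_6,E_7,E_8$.*

**Theorem B.** *Let $\mathfrak g=\mathfrak{so}_N$ with $N\ge5$. Let $\lambda\neq0$ be dominant with support $I$, and let $G/P\subset\mathbb P(V_\lambda)$ be the highest weight orbit.*

1. *The variety $\mathcal F^a_\lambda$ is a flat degeneration of $G/P$. It is isomorphic to the closure of the highest weight orbit in $\prod_{i\in I}\mathbb P(V^a_{\omega_i})$, so it depends only on $I$.*
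2. *Its homogeneous coordinate ring is $\bigoplus_d(V^a_{d\lambda})^*$. This ring is normal and Cohen–Macaulay, with rational singularities.*
3. *It is a Gorenstein Fano variety with rational, hence canonical, singularities.*
4. *For $\mu=\sum_{i\in I}\mu_i\omega_i$ dominant, let $\mathcal L_\mu$ be the restriction of $\boxtimes_i\mathcal O(\mu_i)$. Then $H^0(\mathcal F^a_\lambda,\mathcal L_\mu)=(V_\mu^a)^*$ and $H^{>0}(\mathcal F^a_\lambda,\mathcal L_\mu)=0$.*

**Theorem C.** *In types $E_7$ and $E_8$, the variety $\mathcal F^a_{\omega_2}$ has strictly smaller degree than $G/P\subset\mathbb P(V_{\omega_2})$. It is therefore not a flat degeneration of this embedded variety.*

Vinberg conjectured that, for a homogeneous monomial order, the semigroup of essential signatures is generated by the signatures of fundamental highest weights; see [G2, G3]. This would imply the Cartan property (§2). By Theorem A, the conjecture fails in types $F_4,E_6,E_7,E_8$ for every enumeration of the roots and every homogeneous order.

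The orthogonal proof does not use monomial bases. We degenerate further, to an algebra generated by minors and products of Pfaffians, and compute its Hilbert function on a Bott–Samelson variety. The use of such a tower follows [FF, FFiL], and the use of a group of about twice the rank follows [CL]. No computer calculations are used.

## 2. Lowest forms

For spaces of functions $M,M'$, we write $MM'$ for the span of all products. Put $U=\exp\mathfrak n^-$ and
$$R_\lambda=\{u\mapsto\xi(uv_\lambda):\xi\in V_\lambda^*\}\subset\mathbb C[U].$$
Then $R_\lambda\cong V_\lambda^*$ and $R_\lambda R_\mu=R_{\lambda+\mu}$. The *lowest form* of a nonzero function is its first nonzero homogeneous Taylor term at the identity. Let $\mathcal A_\lambda\subset\mathbb C[\mathfrak n^-]$ be the span of the lowest forms of elements of $R_\lambda$.

The function attached to $\xi$ vanishes to order at least $s$ exactly when $\xi(F_{s-1})=0$. Its term of degree $s$ is then $X\mapsto\xi(X^sv_\lambda)/s!$. Hence
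$$\mathcal A_\lambda=\{X\mapsto\xi(e^Xv_\lambda):\xi\in(V^a_\lambda)^*\}\cong(V^a_\lambda)^*.$$
The map (1) is dual to multiplication. Thus the Cartan property says that
$$\mathcal A_\lambda\mathcal A_\mu=\mathcal A_{\lambda+\mu}\quad\text{for all }\lambda,\mu.\tag{2}$$
The homogeneous coordinate ring of $\mathcal F^a_\lambda$ is $\bigoplus_d(\mathcal A_\lambda)^d$.

For a homogeneous monomial order, the essential signatures of highest weight $\lambda$ record the smallest monomials of the elements of $\mathcal A_\lambda$. Smallest monomials multiply, so Vinberg's conjecture implies (2).

We will also restrict to subdiagrams. Let $\mathfrak l$ be the semisimple subalgebra of a subdiagram, with root lattice $Q_{\mathfrak l}$. The weight spaces of $V^a_\lambda$ with weights in $\lambda+Q_{\mathfrak l}$ form the corresponding PBW-graded module for $\mathfrak l$. So the map (1) for $\mathfrak l$ is a direct summand of the linear map (1) for $\mathfrak g$.

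## 3. The Cartan property for orthogonal algebras

### 3.1. A determinantal model

Let $N\ge5$, $n=\lfloor N/2\rfloor$ and $r=N-n$. Write $[k]=\{1,\dots,k\}$ and put
$$\Pi=\{(i,j):1\le i<j,\ i+j\le N\}.$$
Then $|\Pi|$ is the number of positive roots of $\mathfrak{so}_N$. Let $Z$ be the skew $N\times N$ matrix with indeterminate entries $z_{ji}=-z_{ij}$ for $(i,j)\in\Pi$, and zeros elsewhere. Define two families of subspaces of $\mathbb C[Z]$, each containing $1$:

- $P_k$, for $1\le k\le r$, is spanned by the Pfaffians of $Z$ on even subsets of $[k]$.
- $T_k$, for $1\le k<n$, is spanned by the minors of $Z$, of all sizes, with rows in $[N-k]$ and columns in $[k]$.

Let $\varpi_k=\varepsilon_1+\dots+\varepsilon_k$ and $\sigma=\frac12\varpi_n$. For
$$\lambda=m\sigma+\sum_{k=1}^{n-1}m_k\varpi_k,\qquad m,m_k\in\mathbb Z_{\ge0},\tag{3}$$
put
$$C_\lambda=P_r^{\,m}\prod_{k=1}^{n-1}(T_k+P_{k+1}^2)^{m_k}.$$
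In type $B$ every dominant weight has the form (3). In type $D$ this holds up to the diagram automorphism.

**Proposition 1.** *We have $\dim C_\lambda=\dim V_\lambda$, and the ring $\bigoplus_dC_{d\lambda}$ has rational singularities.*

This is proved in §§4–5. We first deduce the Cartan property from it.

### 3.2. Fundamental lowest forms

Give $\mathbb C^N$ coordinates $(c,c_0,\bar c)$, with $c,\bar c\in\mathbb C^n$, and the quadratic form $c\cdot\bar c+c_0^2$. The group $U$ is parametrized by a lower unitriangular matrix $g=1+(y_{li})$, a skew $n\times n$ matrix $S=(s_{li})$, and a vector $x\in\mathbb C^n$. The first $n$ columns of the corresponding element are
$$\begin{pmatrix}1\\x^T\\S-xx^T\end{pmatrix}g.\tag{4}$$
For even $N$, omit $c_0$ and its row, and set $x=0$. Identify $\mathbb C[\mathfrak n^-]$ with $\mathbb C[Z]$ by
$$z_{li}=s_{li},\quad z_{N+1-l,i}=y_{li}\quad(i<l\le n),\qquad z_{n+1,i}=x_i\quad(N\text{ odd}).$$

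The usual Pfaffian coordinates of a pure spinor give $R_\sigma=\mathcal A_\sigma=P_r$. For odd $N$ this uses the isomorphism $OG(n,2n+1)\cong OG^+(n+1,2n+2)$, which sends the span of (4) to the graph of $S$ bordered by $x$.

Apply this to $\mathfrak{so}_{2k+1}$, where $V_{2\sigma}=\Lambda^k\mathbb C^{2k+1}$. The equality $R_{2\sigma}=R_\sigma^2$ becomes the following statement.

$(*)$ *For a generic skew $k\times k$ matrix $S$, the minors of $\binom{x^T}{S-xx^T}$ span the same space as the products of two principal Pfaffians of $\left(\begin{smallmatrix}S&-x\\x^T&0\end{smallmatrix}\right)$.*

For an odd subset $I\subset[k]$, let $p_I(x)$ be the Pfaffian of the bordered matrix on $I\cup\{k+1\}$. It is linear in $x$. Below, $s_l$, $y_l$ and $x$ denote the rows of $S$, the rows of $g-1$, and the vector $x$, each truncated to its first $k$ entries.

Taking the parts of degree at most one in $x$ in $(*)$ gives $P_kP_{k+1}\subset T_k$. Therefore
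$$T_k+P_{k+1}^2=T_k+\operatorname{span}\{p_I(s_{k+1})p_J(s_{k+1})\}.\tag{5}$$

**Lemma 2.** *For $k<n$, the space $\mathcal A_{\varpi_k}$ contains $T_k$ and, for all odd $I,J\subset[k]$, the polynomials*
$$q_{IJ}=p_I(x)p_J(x)+\frac12\sum_{l=k+1}^n\big(p_I(y_l)p_J(s_l)+p_I(s_l)p_J(y_l)\big).$$

*Proof.* The space $R_{\varpi_k}$ is spanned by the maximal minors of the first $k$ columns of (4). Use unipotent column operations to make the top $k\times k$ block the identity. Then $R_{\varpi_k}$ is spanned by all minors of the remaining $(N-k)\times k$ matrix. Up to the order of its rows, the linear part of this matrix is the submatrix of $Z$ defining $T_k$. Hence $T_k\subset\mathcal A_{\varpi_k}$.

The remaining matrix consists of rows $\tilde y_l,\tilde s_l$ for $l>k$, a row $\tilde x$, and a $k\times k$ block $\tilde S-H$, with $\tilde S$ skew and $H$ symmetric. Here a tilde indicates a change by terms of order at least two. Since the columns span an isotropic space, $H$ is the matrix of the quadratic form
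$$v\mapsto(\tilde x\cdot v)^2+\sum_{l>k}(\tilde y_l\cdot v)(\tilde s_l\cdot v).$$

By $(*)$ and parity in $x$, we have $p_I(x)p_J(x)=F(S-xx^T)$ for a linear combination $F$ of minors of a $k\times k$ matrix. By homogeneity we may take them all of size $d=(|I|+|J|)/2$. Comparing degrees in $x$ gives
$$F(S)=0,\qquad -dF_S(xx^T)=p_I(x)p_J(x)$$
for all skew $S$. Thus $F(\tilde S-H)\in R_{\varpi_k}$ vanishes to order at least $d+1$. Polarizing the second identity shows that its term of degree $d+1$ is $q_{IJ}$. ∎

### 3.3. A second degeneration

Let $\phi$ be the automorphism of $\mathbb C[Z][t^{\pm1}]$ that fixes $t,S,x$ and sends
$$y_{li}\mapsto y_{li}+t^{\,l-n-1}s_{li}.$$
For a finite-dimensional subspace $M\subset\mathbb C[Z]$, put
$$\widetilde M=\phi(M[t^{\pm1}])\cap\mathbb C[Z][t],\qquad \lim M=\widetilde M|_{t=0}.$$
The $\mathbb C[t]$-module $\widetilde M$ is saturated and free of rank $\dim M$. So $\dim\lim M=\dim M$. Also $(\lim M)(\lim M')\subset\lim(MM')$.

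The substitution fixes $P_r$. It preserves $T_k[t^{\pm1}]$, on which it acts by row operations. Moreover, $t^{n-k}\phi(q_{IJ})$ is polynomial in $t$, with value $p_I(s_{k+1})p_J(s_{k+1})$ at $t=0$. By (5) and Lemma 2,
$$\lim\mathcal A_{\varpi_k}\supset T_k+P_{k+1}^2.$$
Proposition 1 now gives
$$\dim V_\lambda=\dim\mathcal A_\lambda\ \ge\ \dim\Big(\mathcal A_\sigma^m\prod_k\mathcal A_{\varpi_k}^{m_k}\Big)\ \ge\ \dim C_\lambda=\dim V_\lambda .$$
Consequently
$$\mathcal A_\lambda=\mathcal A_\sigma^m\prod_k\mathcal A_{\varpi_k}^{m_k},\qquad \lim\mathcal A_\lambda=C_\lambda.\tag{6}$$
This proves (2) in type $B$. In type $D$, apply (6) and its image under the diagram automorphism. All that remains is to factor the space attached to $\varpi_{n-1}=\omega_{n-1}+\omega_n$.

**Lemma 3.** *In type $D_n$ we have $\mathcal A_{\varpi_{n-1}}=\mathcal A_{\omega_{n-1}}\mathcal A_{\omega_n}$.*

*Proof.* Put $k=n-1$ and $K=\mathrm{Spin}_{2k}\times\mathrm{Spin}_2$. The three spaces $R_\nu$ involved are spaces of sections on $OG(k,2n)$. Its big cell has coordinates $\tilde S,\tilde y_n,\tilde s_n$, and the $K$-orbit of the base point is given there by $\tilde y_n=\tilde s_n=0$.

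A weight vector is homogeneous for $\deg\tilde S=2$ and $\deg\tilde y_n=\deg\tilde s_n=1$. Its lowest form is therefore its lowest term along this orbit. So each $\mathcal A_\nu$ is the associated graded space of a $K$-stable filtration of $R_\nu$, and multiplication is $K$-equivariant. It has the form
$$\big(\Delta_+(\tfrac12)\oplus\Delta_-(-\tfrac12)\big)\otimes\big(\Delta_+(-\tfrac12)\oplus\Delta_-(\tfrac12)\big)\to
\Lambda^k_+\oplus\Lambda^k_-\oplus\Lambda^{k-1}(1)\oplus\Lambda^{k-1}(-1)\oplus\Lambda^{k-2}.$$
Here $\Delta_\pm$ are the half-spin modules, $\Lambda^j=\Lambda^j\mathbb C^{2k}$, and parentheses record the $\mathrm{Spin}_2$-weights.

Products of highest weight vectors are nonzero, so the image contains the first four summands. The two copies of $\Delta_-$ are spanned by the $p_I(y_n)$ and by the $p_I(s_n)$. They are identified by the reflection exchanging $c_n$ and $\bar c_n$. The image of $\Lambda^2\Delta_-$ contains $y_{n1}s_{n2}-y_{n2}s_{n1}\ne0$. Since $\Lambda^2\Delta_-$ contains neither of $\Lambda^k_\pm$, its image is $\Lambda^{k-2}$. ∎

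## 4. The model on a Bott–Samelson variety

### 4.1. The variety and its line bundles

Let $\mathbb C^{2N}$ have a hyperbolic basis $e_{\pm1},\dots,e_{\pm N}$, with weights $\pm\delta_i$. Put
$$W_j=\langle e_{j+1},\dots,e_N\rangle,\qquad \Lambda_1=W_1+\mathbb Ce_{-1}.$$
Let $\mathcal B$ be the variety of collections $(L_{ij})_{(i,j)\in\Pi}$ with
$$\dim L_{ij}=N-j+i,\qquad L_{i-1,j}\subset L_{ij}\subset L_{i,j-1}.\tag{7}$$
Here $L_{0j}=W_j$ and $L_{ii}=\Lambda_i$, where $\Lambda_{i+1}$ is the maximal isotropic subspace other than $\Lambda_i$ that contains $L_{i,i+1}$. We abbreviate
$$H_i=L_{i,i+1},\qquad L_i=L_{i,N-i}.$$

This is a Bott–Samelson variety for $\mathrm{Spin}_{2N}$. Take the simple roots $\beta_0=\delta_1+\delta_2$ and $\beta_j=\delta_{j+1}-\delta_j$, and list $\Pi$ lexicographically. The letter at $(i,j)$ is $j-i$ if $j-i\ge2$. The letter at $(i,i+1)$ is $0$ for odd $i$ and $1$ for even $i$. The corresponding step changes the current isotropic flag by inserting $L_{ij}$, respectively $\Lambda_{i+1}$.

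The word is reduced, with inversion root $\delta_i+\delta_j$ at $(i,j)$. The open cell is $\operatorname{Spec}\mathbb C[Z]$, on which
$$L_{ij}=W_j+\Big\langle e_{-a}+\sum_bz_{ba}e_b:\ a\le i\Big\rangle.$$
Its complement is a simple normal crossing divisor $\sum D_{ij}$.

For each position in the word, pull back the fundamental line bundle of its letter from the flag at that position. We use two known facts about any tensor product $\mathcal M$ of nonnegative powers of these bundles.

- **(BS1)** $H^{>0}(\mathcal B,\mathcal M)=0$ [LT].
- **(BS2)** $H^0(\mathcal B,\mathcal M)$ is spanned by products of sections pulled back from the fundamental representations, one for each factor [LLM].

Let $\mathcal T_k$, for $k<n$, be the bundle at position $(k,N-k)$. Let $\mathcal P_k$, for $2\le k\le r$, be the bundle at $(k-1,k)$, and put $\mathcal P_1=\mathcal O$. Thus
$$\mathcal T_k=\det L_k^*,\qquad\mathcal P_k^2=\det\Lambda_k^*,\qquad\mathcal P_k\mathcal P_{k+1}=\det H_k^*.$$
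Trivialize these bundles on the open cell. By (BS2), the spaces of sections of $\mathcal T_k$ and $\mathcal P_k$ are then $T_k$ and $P_k$.

Let $\gamma$ be the extremal weight at a given position. By the Chevalley–Demazure formula [De], the section $1$ of its bundle vanishes along $D_{ij}$ to order $-(\gamma,\delta_i+\delta_j)$ if $(i,j)$ is not later than that position, and to order zero otherwise. For $\mathcal T_k$ and $\mathcal P_k$ the extremal weights are
$$-\sum_{a\le k}\delta_a+\sum_{a>N-k}\delta_a\qquad\text{and}\qquad\tfrac12\Big(-\sum_{a\le k}\delta_a+\sum_{a>k}\delta_a\Big).$$
As subsheaves of the sheaf of rational functions, we therefore have
$$\mathcal P_k=\mathcal O\Big(\sum_{j\le k}D_{ij}\Big),\qquad
\mathcal T_k=\mathcal P_k^2\Big(\sum_{i\le k<j\le N-k}D_{ij}\Big).$$
If $d_{ij}$ is a local equation of $D_{ij}$, it follows that locally
$$\mathcal P_{k+1}^2=g_k^{-1}\mathcal P_k\mathcal P_{k+1},\qquad\mathcal T_k=h_k^{-1}\mathcal P_k\mathcal P_{k+1},\tag{8}$$
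where
$$g_k=\prod_{i\le k}d_{i,k+1},\qquad h_k=\prod_{i\le k,\ k+2\le j\le N-k}d_{ij}.$$

### 4.2. A Koszul resolution

**Lemma 4.** *Regard the $d_{ij}$ as indeterminates. The binomials $g_k\eta_k-h_k\xi_k$, for $1\le k<n$, form a regular sequence in $\mathbb C[d,\xi,\eta]$. The quotient $Q$ embeds into $\mathbb C[d^{\pm1},u]$ by $\xi_k\mapsto u_k/h_k$, $\eta_k\mapsto u_k/g_k$. It is a normal affine semigroup ring.*

*Proof.* Choose a monomial order with leading terms $g_k\eta_k$. These are squarefree and pairwise coprime. So the binomials are a regular sequence and a Gröbner basis, and $Q$ has a basis of monomials divisible by no $g_k\eta_k$.

The Laurent monomials mapping to $d^\gamma\prod u_k^{m_k}$ are
$$d^\gamma\prod_k(h_k\xi_k)^{m_k-j_k}(g_k\eta_k)^{j_k},\qquad j\in\mathbb Z^{n-1}.$$
Call one of them *normalized* if, for each $k$, the smallest exponent among the variables of $g_k\eta_k$ is zero. Those exponents depend only on $j_1,\dots,j_k$, and they all increase by one when $j_k$ does. So there is exactly one normalized preimage.

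The basis monomials of $Q$ are the normalized monomials with nonnegative exponents. This proves injectivity. It also shows that a Laurent monomial lies in the image exactly when its normalized preimage has nonnegative exponents. Normalization commutes with positive powers, so the semigroup is saturated. ∎

Define the fractional ideal sheaves
$$\mathcal S_\lambda=\mathcal P_r^m\prod_k(\mathcal T_k+\mathcal P_{k+1}^2)^{m_k}.$$
Near any point of $\mathcal B$, the $d_{ij}$ can be chosen to define an étale map to $\mathbb A^\Pi$. By (8) and Lemma 4, the algebra $\bigoplus_\lambda\mathcal S_\lambda$ is locally the base change of a polynomial ring in one variable over $Q$.

Hence $\mathcal S_\lambda$ is resolved by the Koszul complex
$$\mathcal P_r^m\otimes\bigotimes_k\Big[\mathcal P_k\mathcal P_{k+1}\otimes\mathrm{Sym}^{m_k-1}(\mathcal T_k\oplus\mathcal P_{k+1}^2)\to\mathrm{Sym}^{m_k}(\mathcal T_k\oplus\mathcal P_{k+1}^2)\Big],$$
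where $\mathrm{Sym}^{-1}=0$. Every term is a sum of bundles to which (BS1) and (BS2) apply. Thus the higher cohomology of $\mathcal S_\lambda$ vanishes, and its sections all come from the degree-zero term:
$$H^{>0}(\mathcal B,\mathcal S_\lambda)=0,\qquad H^0(\mathcal B,\mathcal S_\lambda)=C_\lambda.\tag{9}$$
In particular,
$$\dim C_\lambda=\chi\Big(\mathcal B,\ \mathcal P_r^m\prod_{k<n}\Phi_k\Big),\qquad
\Phi_k=\mathcal T_k^{m_k}+\big(1-\mathcal P_k\mathcal P_{k+1}^{-1}\big)\sum_{j=1}^{m_k}\mathcal T_k^{m_k-j}\mathcal P_{k+1}^{2j},\tag{10}$$
where $\Phi_k$ is a class in K-theory.

The relative spectrum $\mathcal Y=\operatorname{Spec}_{\mathcal B}\bigoplus\mathcal S_\lambda$ is locally étale over a normal toric variety, so it has rational singularities. The map $f:\mathcal Y\to\operatorname{Spec}\bigoplus C_\lambda$ is proper, since the $\mathcal S_\lambda$ are globally generated. By (9), $Rf_*\mathcal O=\mathcal O$.

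Kovács' criterion [Ko] says that the target has rational singularities whenever the source does and $\mathcal O\to Rf_*\mathcal O$ splits. So $\bigoplus C_\lambda$ has rational singularities. By Boutot's theorem [Bo], so does its direct summand $\bigoplus_dC_{d\lambda}$. This proves the second assertion of Proposition 1.

## 5. The Euler characteristic

We show that (10) equals $\dim V_\lambda$.

### 5.1. Forgetting the intermediate subspaces

Let $O_k\cong OG^+(k,2k)$ be the family of maximal isotropic subspaces containing $W_k$ to which $W_k+\langle e_{-1},\dots,e_{-k}\rangle$ belongs. Let $\widetilde O_k\subset O_k\times O_{k+1}$ consist of the pairs $(\Lambda_k,\Lambda_{k+1})$ that meet in a hyperplane $H_k$. It is a $\mathbb P^k$-bundle over $O_k$.

For $1\le k\le n$, let $\mathcal G_k$ parametrize the collections $(\Lambda_j,L_j)_{k\le j\le n}$ with
$$\Lambda_j\in O_j,\qquad(\Lambda_j,\Lambda_{j+1})\in\widetilde O_j\ \ (j<n),\qquad W_{N-j}\subset L_j\subset\Lambda_j,\qquad\dim L_j/W_{N-j}=j.$$
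It is smooth. Put $\mathcal U_j=(L_j/W_{N-j})^*$, so that $\mathcal T_j=\det\mathcal U_j$. For even $N$ we have $\mathcal G_n=O_n$. For odd $N$ we have $\mathcal G_n=\widetilde O_n$, with $L_n=H_n$. Thus all the classes in (10) come from $\mathcal G_1$.

Define $Y\subset\mathcal G_1$ in two steps. First impose $L_k\subset H_k$ for $k<n$, which gives a smooth subvariety. On it impose $L_k\subset L_{k+1}$, which is the vanishing of a section of $\mathcal U_k\otimes\Lambda_{k+1}/L_{k+1}$. The expected dimension is
$$\binom n2+n(N-2n)+\sum_{k<n}\big(k(N-2k-1)-k(N-2k-2)\big)=|\Pi|.$$

**Lemma 5.** *The scheme $Y$ is integral of the expected dimension. The natural map $\pi:\mathcal B\to Y$ satisfies $R\pi_*\mathcal O_{\mathcal B}=\mathcal O_Y$.*

*Proof.* We first show that $\pi$ is surjective. A point of $Y$ prescribes $L_{i,i+1}$ and $L_{i,N-i}$. Choose the remaining $L_{ij}$, by descending induction on $i+j$, so that
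$$L_{i,j+1}+W_j\ \subset\ L_{ij}\ \subset\ L_{i+1,j}\cap H_i.$$
The left side lies in the right side. For $i+j=N-1$ this follows from the equations of $Y$. Otherwise it follows from the earlier choices, which give $L_{i,j+1}\subset H_i$ and $L_{i,j+1}\subset L_{i+1,j+1}\subset L_{i+1,j}$.

The left side has dimension at most $N-j+i$, because $W_{j+1}\subset L_{i,j+1}$. The right side has at least this dimension, because $H_i$ is a hyperplane in $\Lambda_{i+1}\supset L_{i+1,j}$. So the choice is possible, and the resulting collection satisfies (7).

The map $\pi$ is injective on the open cell, since $L_i$ determines the $z_{ji}$. Thus $Y$ is irreducible of the expected dimension, and so is a local complete intersection. On the nonempty open set where $L_{k+1}\not\subset H_k$ for all $k<n$, the equations successively cut out Grassmann bundles of subspaces $L_k\subset H_k\cap L_{k+1}$. So $Y$ is generically smooth, hence reduced.

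The product $\mathcal M$ of all the $\mathcal T_k$ and $\mathcal P_k$ is ample on $Y$. For $d\geq 0$, the bundle $\pi^*\mathcal M^d$ has no higher cohomology by (BS1), and all its sections come from $Y$ by (BS2). Taking $d$ large proves the last assertion. ∎

It follows that the class of $\mathcal B$ pushes forward to $\prod_{k<n}\kappa_k\in K(\mathcal G_1)$, where
$$\kappa_k=\lambda_{-1}(\mathcal U_k^*\otimes\mathcal Q_k^*),\qquad\mathcal Q_k=\Lambda_k/H_k\oplus\Lambda_{k+1}/L_{k+1},$$
and $\lambda_{-1}$ is the alternating sum of exterior powers. Therefore
$$\dim C_\lambda=\chi\Big(\mathcal G_1,\ \mathcal P_r^m\prod_{k<n}\kappa_k\Phi_k\Big).\tag{11}$$

### 5.2. Two pushforward formulas

Write $s_\nu[\cdot]$ for the Schur operation on K-theory. All pushforwards below are in K-theory.

**Grassmann bundles.** Let $q$ be the projection of the bundle of $k$-planes in $\mathcal E$, with dual tautological bundle $\mathcal U$. Let $\mathcal Q$ be a bundle on the base with $\operatorname{rk}\mathcal E-\operatorname{rk}\mathcal Q\ge k$. For a partition $\nu$ with at most $k$ parts,
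$$q_*\big(s_\nu[\mathcal U]\,\lambda_{-1}(\mathcal U^*\otimes\mathcal Q^*)\big)=s_\nu[\mathcal E^*-\mathcal Q^*].\tag{12}$$

To see this, define $s_\beta$ for integer sequences $\beta$ by the bialternant formula. The class being pushed forward is
$$\sum_{0\le\alpha_i\le\operatorname{rk}\mathcal Q}s_{\nu-\alpha}[\mathcal U]\prod_{i=1}^k(-1)^{\alpha_i}\Lambda^{\alpha_i}\mathcal Q^*.$$
By Bott's theorem, $q_*s_\beta[\mathcal U]=s_\beta[\mathcal E^*]$. The rank condition gives $\nu_i-\alpha_i+\operatorname{rk}\mathcal E-i\ge0$, so the Jacobi–Trudi formula applies to each term. Summing the determinants row by row gives (12).

**The map $b:\widetilde O_k\to O_{k+1}$.** Pairing with $e_{k+1}$ is a section of $(\Lambda_{k+1}/W_{k+1})^*$. Its zero scheme is $\Sigma=\{e_{k+1}\in\Lambda_{k+1}\}$. In a skew-matrix chart around a point of $\Sigma$, the section is one row of the matrix. So $\Sigma$ is smooth of codimension $k$. Its normal bundle is $(\Lambda_{k+1}/W_k)^*$, whose determinant is the restriction of
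$$p=\mathcal P_{k+1}^2.$$

Away from $\Sigma$, the hyperplane $H_k$ is the kernel of this section. Hence $b$ is the blow-up of $\Sigma$, and the line bundle of its exceptional divisor is
$$\zeta=(\Lambda_{k+1}/H_k)^*=\mathcal P_{k+1}\mathcal P_k^{-1}.$$
Put $c=[\mathcal O_\Sigma]$. The cohomology of the exceptional $\mathbb P^{k-1}$-bundle gives
$$b_*\zeta^{-1}=1-c,\qquad b_*\zeta^i=1\quad(0\le i<k),\qquad b_*\zeta^k=1+(-1)^{k-1}pc.$$
These formulas also hold for $k=1$. For $\psi(\zeta)=\sum_{i=0}^k\psi_i(-\zeta)^i$, with coefficients from the base, we obtain
$$b_*\psi=\psi(1)-cp\,\psi_k,\qquad b_*\big((1-\zeta^{-1})\psi\big)=c\,(\psi_0-p\,\psi_k).\tag{13}$$

### 5.3. A telescoping identity

**Lemma 6.** *Let $k<n$, and let $\nu$ have fewer than $k$ parts. Under $\mathcal G_k\to\mathcal G_{k+1}$, the class $\kappa_k\Phi_k\,s_\nu[\mathcal U_k]$ pushes forward to $s_{\nu+m_k(1^k)}[\mathcal U_{k+1}]$.*

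*Proof.* The map is the Grassmann bundle of $k$-planes in $\mathcal E=\Lambda_k/W_{N-k}$, followed by a smooth base change of $b$. We have
$$\mathcal E^*-\mathcal Q_k^*=\mathcal U_{k+1}+1-\zeta,$$
which has rank $k+1$. Put
$$\psi^{(j)}(\zeta)=s_{\nu+j(1^k)}[\mathcal U_{k+1}+1-\zeta],\qquad
\tau_j=s_{\nu+j(1^k)}[\mathcal U_{k+1}+1],\qquad\tau_{-1}=0.$$
By (12), the first pushforward is
$$\psi^{(m_k)}+(1-\zeta^{-1})\sum_{j=1}^{m_k}p^j\psi^{(m_k-j)}.$$

The identity $s_\beta[X-\zeta]=\sum_i(-\zeta)^is_{\beta/(1^i)}[X]$ shows that $\psi^{(j)}$ has degree at most $k$ in $\zeta$. It also gives $\psi^{(j)}_0=\tau_j$ and $\psi^{(j)}_k=\tau_{j-1}$. By (13), the second pushforward is
$$\psi^{(m_k)}(1)-cp\,\tau_{m_k-1}+c\sum_{j=1}^{m_k}p^j\big(\tau_{m_k-j}-p\,\tau_{m_k-j-1}\big).$$
The sum telescopes and cancels the second term. The remaining term is the asserted class. ∎

Apply Lemma 6 to (11) for $k=1,\dots,n-1$, starting from the empty partition. With $\nu=\sum_km_k(1^k)$, we get
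$$\dim C_\lambda=\chi\big(\mathcal G_n,\ \mathcal P_r^m\,s_\nu[\mathcal U_n]\big).$$

If $N$ is even, then $\mathcal G_n=OG^+(n,2n)$, and this number is $\dim V_\lambda$ by the Borel–Weil–Bott theorem.

If $N$ is odd, then $\mathcal G_n=\widetilde O_n$ and $\mathcal U_n=\mathcal V-\zeta$, where $\mathcal V=(\Lambda_{n+1}/W_{n+1})^*$. Since $\nu$ has fewer than $n$ parts, (13) gives $b_*s_\nu[\mathcal U_n]=s_\nu[\mathcal V-1]$. Under $O_{n+1}\cong OG(n,2n+1)$, the class $\mathcal V-1$ is that of the dual tautological bundle. Borel–Weil–Bott again gives $\dim V_\lambda$.

This completes the proof of Proposition 1, and hence of the Cartan property in types $B$ and $D$. ∎

## 6. Proof of Theorem B

We may assume that $\lambda$ has the form (3).

**Part 1.** By (2), the coordinate ring of $\mathcal F^a_\lambda$ is $\mathcal A(\lambda)=\bigoplus_d\mathcal A_{d\lambda}$. This is the associated graded ring of $\bigoplus_dR_{d\lambda}$ for the order of vanishing. The Rees construction gives the flat family. Since $\mathcal A_\lambda=\prod_i\mathcal A_{\omega_i}^{\lambda_i}$, the variety is a Segre–Veronese image of the orbit closure in $\prod_{i\in I}\mathbb P(V^a_{\omega_i})$.

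**Part 2.** Consider the flat $\mathbb C[t]$-algebra $\bigoplus_d\widetilde{\mathcal A}_{d\lambda}$ of §3.3. Its fibres over $t\ne0$ are isomorphic to $\mathcal A(\lambda)$. By (6), its fibre over $0$ is $\bigoplus_dC_{d\lambda}$. All fibres are generated in degree one, so the algebra is finitely generated.

The special fibre has rational singularities by Proposition 1. By Elkik's openness theorem [El], nearby fibres have a rational singularity at the vertex. They are cones, so all their singularities are rational. In particular, $\mathcal A(\lambda)$ is normal and Cohen–Macaulay.

**Part 3.** Rationality follows from Part 2. By Part 1 we may take $\lambda$ to be the anticanonical weight of $G/P$. Then $\bigoplus_dR_{d\lambda}$ is Gorenstein with $a$-invariant $-1$. The Cohen–Macaulay domain $\mathcal A(\lambda)$ has the same Hilbert series. By Stanley's criterion [St], it too is Gorenstein with $a$-invariant $-1$. Thus the dualizing sheaf of $\mathcal F^a_\lambda$ is $\mathcal O(-1)$.

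**Part 4.** The bundle $\mathcal L_\mu$ is nef. By Part 3 and Kawamata–Viehweg vanishing, it has no higher cohomology. If $\mu$ has support exactly $I$, projective normality gives $\chi(\mathcal L_\mu)=\dim V_\mu$. Both sides are polynomial in the $\mu_i$, so the equality holds for all dominant $\mu$ supported in $I$. The inclusion $\mathcal A_\mu\subset H^0(\mathcal L_\mu)$ is therefore an equality. ∎

## 7. The exceptional types

### 7.1. Setup for $F_4$ and $E_6$

Let $\mathfrak g$ be of type $F_4$ or $E_6$, and let $\mu=\omega_3$. The highest root $\theta$ is $\omega_1$ in type $F_4$ and $\omega_2$ in type $E_6$. We will prove that
$$\mathcal A_\theta\mathcal A_\mu\ne\mathcal A_{\theta+\mu}.\tag{14}$$

Grade $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$ by $\theta^\vee$, and let $\mathfrak l=[\mathfrak g_0,\mathfrak g_0]$. With $A=\mathbb C^6$, we have:

| $\mathfrak g$ | $\mathfrak l$ | $\mathfrak g_{-1}$ |
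|---|---|---|
| $E_6$ | $\mathfrak{sl}(A)$ | $\Lambda^3A$ |
| $F_4$ | $\mathfrak{sp}(A)$ | the primitive part $\Lambda_0^3A$ |

The weight $\mu$ restricts to the second fundamental weight of $\mathfrak l$, with highest weight vector $e_1\wedge e_2$. For the simple root $\alpha$ outside $\mathfrak l$, the root vector $f_\alpha\in\mathfrak g_{-1}$ is $e_1\wedge e_2\wedge e_3$. Put $A_0=\langle e_1,e_2\rangle$. Call a linearly independent triple in $A$ *admissible* if $\mathfrak g=E_6$, or if $\mathfrak g=F_4$ and its span is isotropic.

Write $u\in U$ as $\exp(X+X')\,y$, with $X\in\mathfrak g_{-1}$, $X'\in\mathfrak g_{-2}$ and $y\in\exp(\mathfrak n^-\cap\mathfrak l)$. Give $X,X',y$ *depths* $1,2,0$. Depth comes from a cocharacter, so it grades every $R_\lambda$. Each $\mathcal A_\lambda$ is thus bigraded by depth $w$ and degree $o$.

Consider the functions $y\mapsto\varphi(ye_1\wedge ye_2)$, for $\varphi\in\Lambda^2A^*$. Those vanishing to order at least two at the identity are exactly the functions with $\varphi\in\Lambda^2(A/A_0)^*$. In the symplectic case, one first subtracts a multiple of the symplectic form, which gives the zero function.

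For such a $\varphi\neq0$, the order is exactly two. Indeed, the quadratic form $\delta\mapsto\varphi(\delta e_1\wedge\delta e_2)$ on $\operatorname{Hom}(A_0,A/A_0)$ has rank at least four. So it does not vanish on the tangent space to the orbit of $A_0$, which has codimension at most one.

For a polynomial map $\varphi:\mathfrak g_{-1}\to\Lambda^2(A/A_0)^*$, put
$$f_\varphi(u)=\varphi(X)(ye_1\wedge ye_2).$$
Dualize the presentation $V_\lambda=\mathrm U(\mathfrak n^-)/\sum_i\mathrm U(\mathfrak n^-)f_{\alpha_i}^{\lambda_i+1}$. It says that $f\in R_\lambda$ if and only if $\deg_tf(u\exp tf_{\alpha_i})\le\lambda_i$ for all $u$ and $i$.

For $f_\varphi$ and $\lambda=c\theta+\mu$, the conditions at the simple roots of $\mathfrak l$ hold automatically. Right multiplication by $\exp tf_\alpha$ fixes $y$ and replaces $X$ by $X+t\,y(e_1\wedge e_2\wedge e_3)$. By density of the big cell, $f_\varphi\in R_{c\theta+\mu}$ if and only if
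$$\deg_t\ \varphi(X+t\,v_1\wedge v_2\wedge v_3)(v_1\wedge v_2)\le c\tag{15}$$
for all $X$ and all admissible triples.

### 7.2. Bounds for the two factors

**Lemma 7.** *The bidegrees $(w,o)$ in $\mathcal A_\theta$ satisfy $o\le\min(w,2)$. Those in $\mathcal A_\mu$ satisfy $o\le w+2$, with equality only if $w\le1$.*

*Proof.* Functions in $R_\theta$ are independent of $y$, so $o\le w$. In the adjoint module, $F_2$ is $\mathfrak n$-stable and contains the lowest weight vector $f_\theta^2v_\theta$. It is thus the whole module, so $o\le2$.

An element of $R_\mu$ of depth $w$ is a sum of monomials in $X,X'$ times functions $\varphi(ye_1\wedge ye_2)$. Its order is therefore at most $w+2$. Equality forces it to be $f_\varphi$, with $\varphi$ homogeneous of degree $w$ and satisfying (15) with $c=0$. Suppose $w\ge2$. We show that $\varphi=0$.

Regard three-vectors as linear forms on $\mathfrak g_{-1}$ through the wedge pairing. Let $W\supset A_0$ be four-dimensional, and nondegenerate in type $F_4$. Choose a basis $v_0,v$ of $W$ modulo $A_0$, and put $\varphi_W(X)=\varphi(X)(v_0\wedge v)$. Up to a scalar, this depends only on $W$.

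By (15) and density, $\varphi_W$ is invariant under translation by every admissible $v_1\wedge v_2\wedge v_3$ with $v_1,v_2\in W$. These vectors span $\Lambda^2W\wedge A$ in type $E_6$, and $\Lambda_0^2W\wedge W^\perp$ in type $F_4$. In both cases the span has codimension four in $\mathfrak g_{-1}$, with annihilator $\Lambda^3W$. Hence
$$\varphi_W\in\mathrm{Sym}^w(\Lambda^3W).\tag{16}$$

Choose $v'\notin W$, with $v'\in W^\perp$ in type $F_4$. Let $\pi_1,\pi_2,\pi_3$ be a basis of $\Lambda^2\langle e_1,e_2,v_0\rangle$, and put
$$\tau=e_1\wedge e_2\wedge v_0,\qquad a_i=\pi_i\wedge v,\qquad b_i=\pi_i\wedge v'.$$

These seven linear forms on $\mathfrak g_{-1}$ are independent. This is clear in type $E_6$. In type $F_4$, the annihilator of $\Lambda^3_0A$ is $\Omega\wedge A$, where $\Omega=\Omega_W+\Omega_{W^\perp}$ is the symplectic bivector. Suppose $\Omega\wedge z$ lies in the span of the seven three-vectors. Its component in $W\otimes\Lambda^2W^\perp$ forces $z\in W^\perp$. Its component $\Omega_W\wedge z$ then forces $z=0$, since $\Omega_W$ has rank four.

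Apply (16) to the spaces $\langle e_1,e_2,v_0,v+tv'\rangle$. We obtain polynomials $p_t$, homogeneous of degree $w$, with
$$\varphi(X)\big(v_0\wedge(v+tv')\big)=p_t(\tau,a+tb).$$
The left side has degree at most one in $t$. Setting $b=0$ shows that $p_t=p+tp'$. Setting $a=0$ shows that $p(\tau,tb)+tp'(\tau,tb)$ has degree at most one in $t$. Separating degrees in $b$, we see that $p$ has degree at most one in its last three arguments.

Since $w\ge2$, the form $\tau$ divides $\varphi_W=p(\tau,a)$. Varying $v_0$ in $W$ gives infinitely many pairwise nonproportional linear factors. So $\varphi_W=0$. This holds for a dense set of $W$, hence $\varphi=0$. ∎

### 7.3. An extra generator

**Lemma 8.** *The space $\mathcal A_{\theta+\mu}$ contains a nonzero element of bidegree $(4,6)$.*

*Proof.* Identify $\Lambda^6A$ with $\mathbb C$. Let $h_X\in\operatorname{End}A$ be the classical quadratic covariant of a three-vector (see [Hi]):
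$$\xi(h_Xv)=\iota_\xi X\wedge X\wedge v\qquad(\xi\in A^*,\ v\in A).$$
Define a quartic map $\varphi:\mathfrak g_{-1}\to\Lambda^2(A/A_0)^*$ by
$$\varphi(X)(v_1\wedge v_2)=e_1\wedge e_2\wedge h_Xe_1\wedge h_Xe_2\wedge v_1\wedge v_2.$$

Let $\ell=v_1\wedge v_2\wedge v_3$ and $L=\langle v_1,v_2,v_3\rangle$. Since $h_\ell=0$, we have $h_{X+t\ell}=h_X+th'$. For $\xi$ vanishing on $L$, contracting the identity $X\wedge\ell\wedge v=0$ gives
$$\xi(h'v)=\iota_\xi X\wedge\ell\wedge v=-(X\wedge\ell)\,\xi(v).\tag{17}$$
So $h'$ is a scalar modulo $L$. The coefficient of $t^2$ in $\varphi(X+t\ell)(v_1\wedge v_2)$ is therefore the wedge of $e_1\wedge e_2$ with four vectors of $L$, which is zero. By (15), $f_\varphi\in R_{\theta+\mu}$.

It remains to see that $\varphi\ne0$. Choose $A=L_+\oplus L_-$, with both summands spanned by admissible triples and meeting $A_0$ trivially. Let $X=\ell_++\ell_-$, where $\ell_\pm$ spans $\Lambda^3L_\pm$. Formula (17), applied in both orders, shows that $h_X$ acts on $L_\pm$ by opposite nonzero scalars. Hence $A_0+h_XA_0$ is four-dimensional, and $\varphi(X)\ne0$. So $f_\varphi$ has depth four and order six. ∎

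**Proof of Theorem A.** By Lemma 7, a nonzero bihomogeneous element of $\mathcal A_\theta\mathcal A_\mu$ with $o=w+2$ has $w\le2+1=3$. Lemma 8 therefore proves (14). Restriction to the subdiagram $E_6$, as in §2, gives the failure in types $E_7$ and $E_8$.

Types $B$ and $D$ were treated in §§3–5. Types $A$, $C$ and $G_2$ follow from [FFoL1, FFoL2, G1]. ∎

### 7.4. Proof of Theorem C

In type $E_7$, grade $\mathfrak g$ by the fundamental coweight $H$ at node 2. The degrees range from $-2$ to $2$, and $\omega_2(H)=7/2$. The subalgebra
$$\mathfrak k=\mathfrak g_{-2}\oplus\mathfrak g_0\oplus\mathfrak g_2\cong\mathfrak{sl}_8$$
is the fixed algebra of the split involution.

Elements of $R_{m\omega_2}$ are polynomials in $(X,X')\in\mathfrak g_{-1}\oplus\mathfrak g_{-2}$. Define depth as before. A functional $\xi\in V_{m\omega_2}^*$ of depth $w$ has $H$-eigenvalue $w-7m/2$. Its order satisfies $o\le w$. Equality holds exactly when the polynomial is independent of $X'$, that is, when $\mathfrak g_{-2}\xi=0$.

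If equality holds, all eigenvalues of $H$ on $\mathrm U(\mathfrak k)\xi$ are at least $w-7m/2$. Their sum is zero because $\mathfrak k$ is simple, so $w\le7m/2$. Thus in $\mathcal A_{\omega_2}$, the equality $o=w$ forces $w\le3$.

On the other hand, the Cartan–Helgason theorem gives a nonzero $\mathfrak k$-invariant in $V_{2\omega_2}^*$. Its lowest form $f\in\mathcal A_{2\omega_2}$ has $o=w=7$.

Grade $\mathbb C[\mathfrak n^-]$ by $\gamma=w+c(o-w)$, with $c$ a large integer, and put $M=\mathcal A_{\omega_2}$. Then
$$\gamma\le3\text{ on }M,\qquad\gamma(f)=7.\tag{18}$$
The same holds in type $E_8$. Take $f$ from the subdiagram $E_7$, and subtract from $\gamma$ a large multiple of the grading by the coefficient of $\alpha_8$.

By (18), for large $j$ every $\gamma$-degree in $f^jM$ exceeds $3(2j+1)$. Fix such a $j$ and put $e=2j+1$. For every $d\geq1$, the subspaces $(f^jM)^d$ and $M^{ed}$ of $\mathcal A_{ed\,\omega_2}$ intersect trivially. So
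$$\dim V_{ed\,\omega_2}\ \ge\ \dim M^{ed}+\dim M^d.$$
Both $G/P$ and $\mathcal F^a_{\omega_2}$ have the same dimension $D$. Comparing leading coefficients in $d$ gives
$$\deg G/P\ \ge\ (1+e^{-D})\deg\mathcal F^a_{\omega_2}.\qquad∎$$
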